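# Flag-transitive generalized octagons and hexagons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite thick flag-transitive generalized octagon is a Ree–Tits octagon or its dual. We also prove that every finite thick flag-transitive generalized hexagon of order $(s,s)$, $(s,s^3)$ or $(s^3,s)$ is classical. For hexagons of arbitrary order, a flag-transitive group is almost simple of Lie type, and the hexagon is classical apart from one explicit arithmetic situation. No primitivity is assumed.

## 1. Introduction

Lu, Zhang and Zou [LZZ] start from the question of which symmetry conditions characterize the classical generalized polygons. The central form of this question is the classification of the finite flag-transitive generalized $n$-gons [VM, Appendix E, Problem 7]. It has been open for each of $n=3,4,6,8$. The best previous results are as follows.

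* For $n=3$, Kantor [K] proved that a flag-transitive group either contains $\mathrm{PSL}_3(q)$, acting on a Desarguesian plane, or is a flag-regular Frobenius group of prime degree.
* For $n=4$, Burness, Feng and Lu [BFL], building on [LZZ] and other work, settled the case where the group is also primitive on points and on lines.
* For $n=6,8$, the point-distance-transitive case is settled [BV2]. A flag-transitive group that is primitive on points and lines is almost simple of Lie type [SV], and point-primitivity alone gives the same conclusion [BGPPS]. Point-primitive Suzuki and Ree groups are handled in [MP], and some linear groups in [GPP]. The flag-transitive problem remained open even for primitive groups.

We prove the following. To our knowledge, Theorem A is the first complete solution for any value of $n$.

**Theorem A.** *A finite thick generalized octagon with a flag-transitive automorphism group is, up to duality, the Ree–Tits octagon of ${}^2F_4(q)$ for some $q$.*

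**Theorem B.** *Let $G$ be a flag-transitive automorphism group of a finite thick generalized hexagon $\Gamma$ of order $(s,t)$. Then $G$ is almost simple of Lie type, say in characteristic $p$. Up to duality, $\Gamma$ is the hexagon of $G_2(q)$ or ${}^3D_4(q)$ in each of the following cases:*

1. *$t=s$, $t=s^3$ or $s=t^3$;*
2. *$p\not\equiv1\pmod 3$;*
3. *$p$ does not divide both $s^2+st+t^2$ and $s^2t^2+st+1$.*

In case 1, $s$ and $t$ are not assumed to be prime powers. Every known finite thick hexagon has an order of this shape. We do not settle hexagons for which all three conditions fail.

**Method.** A $p$-local refinement of the Higman–Benson trace method [B] shows that a flag-transitive group has no nontrivial normal $p$-subgroup. For a group of Lie type in characteristic $p$, we apply this to the subpolygon fixed by a Sylow $p$-subgroup of a flag stabilizer and use the Borel–Tits theorem. Short relations between root elements then conflict with the girth. We use the classification of finite simple groups, but no computer calculation of our own.

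## 2. Notation and standard facts

We identify a polygon with its incidence graph. A *weak $n$-gon* is a bipartite graph of diameter $n$ and girth $2n$ with all degrees at least 2. It is *thick* if all degrees are at least 3. Flags are edges, apartments are $2n$-cycles, and vertices at distance $n$ are *opposite*. Order $(s,t)$ means that lines have degree $s+1$ and points have degree $t+1$. We write $a_p$ and $a_{p'}$ for the $p$-part and $p'$-part of an integer $a$.

Throughout, $\Gamma$ is a finite thick $n$-gon of order $(s,t)$ with $n\in\{6,8\}$, and $G\le\operatorname{Aut}\Gamma$ is flag-transitive. We fix a flag $\{x,L\}$ and put $H=G_x\cap G_L$.

Put $w=st$. We use the following parameter restrictions [VM, §1.7], and define $\Lambda$ at the same time.

* If $n=6$, then $u=\sqrt w$ is an integer, $s\le t^3$ and $t\le s^3$. Put $\Lambda=\{\pm u\}$.
* If $n=8$, then $u=\sqrt{2w}$ is an integer, $s\le t^2$ and $t\le s^2$. Put $\Lambda=\{0,\pm u\}$.

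For $\lambda\in\Lambda$ define
$$\theta=(s+1)(t+1),\qquad \theta_\lambda=s+t+\lambda,\qquad \Phi_\lambda=\theta-\theta_\lambda=w+1-\lambda,$$
$$\Phi=\prod_\lambda\Phi_\lambda,\qquad \Psi_\lambda=\Phi/\Phi_\lambda,\qquad \Delta=\prod_\lambda\theta_\lambda .$$
There are $v=(s+1)\Phi$ points, $b=(t+1)\Phi$ lines and $f=\theta\Phi$ flags. The $\Phi_\lambda$ are pairwise coprime, prime to $2st$, and less than $\theta$. The next two statements are elementary.

**(P1)** Let $n=6$. Then $9\nmid\Phi$, and every prime divisor of $\Phi$ other than 3 is $1$ modulo $3$. Also $\theta\ge(u+1)^2$ and $\Psi_\lambda\ge\frac37\Phi_\lambda$. We have $\theta^2<3\Phi$ if $s,t\ge3$, and $\theta^2<2\Phi$ if $s,t\ge5$.

**(P2)** Let $n=8$. Then $\theta^2<\Phi$ and $\Psi_\lambda>\max(2\Phi_\lambda,\Phi_\lambda^2/4)$. Also $\Psi_0\equiv2\pmod{\Phi_0}$. For $\lambda=\pm u$ we have $\Psi_\lambda^2\equiv-16\pmod{\Phi_\lambda}$, and all prime divisors of $\Phi_\lambda$ are $1$ modulo $4$.

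A subgraph is *ideal* if it contains every line through each of its points. The dual notion is *full*. For (G1)–(G3), see [VM, Chapter 1 and §4.4] and [T].

**(G1)** If $X\le G$ fixes no flag, its fixed vertices are pairwise opposite. Otherwise its fixed graph $\operatorname{Fix}(X)$ is a tree of diameter at most $n$ or a weak sub-$n$-gon.

**(G2)** A weak $n$-gon in which all points, or all lines, have degree at least 3 has an order. If this order is $(1,m)$ or $(m,1)$ with $m>1$, it is the subdivision of a thick $(n/2)$-gon of order $(m,m)$. A weak subpolygon containing all lines through the points of one of its apartments is ideal.

**(G3)** (Thas) A proper weak subhexagon of order $(s',t')$ satisfies $(s't')^2\le st$. A proper ideal weak suboctagon has order $(1,t)$, and then $t\le s$.

The next two facts hold because a violation gives a cycle that is too short. The second is essentially [SV, Lemma 3.2(iii)].

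**(G4)** If $y_i\in G_x\setminus H$, $z_i\in G_L\setminus H$ and $y_1z_1\cdots y_kz_k\in H$ with $k\ge1$, then $k\ge n$.

**(G5)** Let $a,a'$ be distinct neighbours of a vertex $c$. An element of $G_a\setminus G_c$ never commutes with an element of $G_{a'}\setminus G_c$.

Finally, connectedness gives:

**(G6)** Every prime divisor of $|H|$ is at most $\max(s,t)$.

## 3. Traces

Let $A$ be the point–line incidence matrix and $M=AA^{\mathsf T}$. The eigenvalues of $M$ are $\theta$ (simple), the $\theta_\lambda$, and $0$. Let $\chi_\lambda$ be the character of $G$ on the $\theta_\lambda$-eigenspace. Lemmas 1 and 2 also hold, with the same proofs, for quadrangles with $s=t$ and $\Lambda=\{0\}$.

**Lemma 1.** *Let $g$ have prime order $p$ and fix no flag, and let $c\not\equiv0\pmod p$. Then $g$ has trace $0$ on the sum of the eigenspaces of $M$ whose eigenvalues are congruent to $c$.*

*Proof.* The element $g$ fixes no point or fixes no line. The nonzero eigenspaces of $AA^{\mathsf T}$ and $A^{\mathsf T}A$ are isomorphic modules, so assume it fixes no point. The permutation module on points is then free over the local ring $\mathbb Z_p\langle g\rangle$. Factors of the minimal polynomial of $M$ belonging to different residue classes are comaximal in $\mathbb Z_p[X]$. So the sum in question is spanned by a direct summand of this module. That summand is free, and $g$ has trace $0$ on it. ∎

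**Lemma 2.** *Let $p$ be odd, and let $C$ be a nonempty union of conjugacy classes of elements of order $p$ that fix no flag.*

(a) *If $p\nmid st\Phi$, then $\Phi$ divides $|C|$.*

(b) *If $p\mid\Phi_\lambda$ and $p\mid\theta$, then $\Psi_\lambda$ divides $|C|$.*

(c) *If $p\mid\Phi_\lambda$ and $p\nmid\Delta$, then $\theta\Psi_\lambda$ divides $|C|$.*

(d) *If $p\mid\Phi_\lambda$ and $p\mid\theta_\mu$ with $\mu\neq\lambda$, then $\theta\Psi_\lambda$ divides $(\theta+\lambda-\mu)|C|$.*

*If $p\nmid st$, one of these cases applies.*

*Proof.* For $k\ge1$, the number $\operatorname{tr}(gM^k)$ counts walks of length $2k$ from a point to its image. Sort these walks by their first flag. Flag-transitivity shows that $f$ divides $\sum_{g\in C}\operatorname{tr}(g\varphi(M))$ for every $\varphi\in X\mathbb Z[X]$.

In all four cases $p\mid f$, and the $\theta_\nu$ are distinct modulo $p$. By Lemma 1, if $\theta_\nu\not\equiv0$, then $\chi_\nu(g)=-1$ when $p\mid\Phi_\nu$, and $\chi_\nu(g)=0$ otherwise. In the four cases take
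$$\varphi=X,\qquad X(X-\theta_\lambda),\qquad X,\qquad X(X-\theta_\mu).$$
Then $\operatorname{tr}(g\varphi(M))$ equals, respectively,
$$\theta,\qquad \theta\Phi_\lambda,\qquad \Phi_\lambda,\qquad \Phi_\lambda(\theta+\lambda-\mu).\qquad∎$$

**Lemma 3.** *Every involution in $G$ fixes a flag.*

*Proof.* If $s$ and $t$ are even, then $f$ is odd. Otherwise $\theta$ is even and all $\theta_\lambda$ are odd. Suppose that an involution $z$ fixes no flag. By duality, assume it fixes no line and exactly $\nu\ge0$ points.

By Lemma 1, $\sum_\lambda\chi_\lambda(z)=0$, so $z$ has trace $\nu-1$ on $\ker M$. For $F(X)=\prod_\lambda(X-\theta_\lambda)$ this gives
$$\operatorname{tr}(zF(M))=\Phi+F(0)(\nu-1).$$

Let $c_i$ be the entry of $F(M)$ at two points at distance $2i$. Then $c_{n/2}=0$. The matrix $F(M)A$ has all entries 1, so $c_i+sc_{i+1}=1$.

If a point is not opposite its image, then $z$ fixes the midpoint of the geodesic joining them. So the point is either fixed, or is one of the $\nu s(t+1)$ points at distance 2 from a fixed point. The latter points are moved distance 4. Hence the trace also equals $\nu(c_0+s(t+1)c_2)$.

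For $n=6$, comparison gives $\nu(1-t^2)=(s^2-1)(t^2-1)$, which is impossible.

For $n=8$, it gives $\nu(st^2+t^3+st+1)=\Phi+\Delta$, so $\nu<w^2+1$. Since no line is fixed, $t$ is odd and therefore $s$ is even. If a line were opposite its image, $z$ would preserve one of the $s+1$ geodesics between them and fix its midpoint, which is a line. So every line is within distance 3 of a fixed point. This gives $\nu(t+1)(w+1)\ge b$, that is, $\nu\ge w^2+1$, a contradiction. ∎

## 4. Normal subgroups

**Proposition 4.** *$O_p(G)=1$ for every prime $p$.*

*Proof.* Let $N\ne1$ be an abelian normal $p$-subgroup. By (G5) and flag-transitivity, no element of $N$ fixes a vertex and moves one of its neighbours. So $N$ is semiregular on vertices. Hence $|N|$ divides $\Phi\gcd(s+1,t+1)$ and $p\nmid st$. By Lemma 3, $p$ is odd. Apply Lemma 2 to $C=N\setminus\{1\}$.

Case (a) is impossible because $|N|\le s+1<\Phi$. Case (c) is impossible because $|N|\le\Phi_\lambda<\theta$.

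In case (b), parity gives $|N|\ge2\Psi_\lambda+1$. If $p\nmid\gcd(s+1,t+1)$, then $|N|\le\Phi_\lambda$. This forces $n=6$, $u=2$ and $p=7$, whereas $\theta=9$. If $p\mid\gcd(s+1,t+1)$, then $\Phi\equiv n/2\pmod p$, so $n=6$ and $p=3$. Then $|N|\le3(u+1)<2\Psi_\lambda+1$, noting that $\Psi_\lambda=7$ if $u=2$.

In case (d), $|N|$ divides $\Phi_\lambda$, and
$$\rho=\frac{(\theta+\lambda-\mu)(|N|-1)}{\theta\Psi_\lambda}$$
is a positive integer. If $n=8$, then $\rho<1$ by (P2). If $n=6$ and $\lambda=u$, then
$$\rho\le\frac{(u^2+4u+1)(u^2-u)}{(u+1)^2(u^2+u+1)}<1.$$
Let $n=6$ and $\lambda=-u$. For $|N|=\Phi_\lambda$ we get $\rho=(1-2u/\theta)(u^2+u)/(u^2-u+1)$. This lies strictly between 1 and 2, because $\theta\ge(u+1)^2$. If $|N|$ is a proper divisor of $\Phi_\lambda$, then $\rho<1$. ∎

**Lemma 5.** *Let $X$ be a flag-transitive automorphism group of a finite weak $n$-gon of order $(s',t')$, and let $O_p(X)\ne1$. If $n=8$, assume that $p$ is odd or $s't'$ is even. Then $n=6$, and one of the following holds:*

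* *$s'=t'=1$ and $p\le3$;*
* *$\{s',t'\}=\{1,m\}$ with $m>1$, $p=m^2+m+1$, and $X$ is flag-regular.*

*Proof.* The thick case is excluded by Proposition 4. If $s'=t'=1$, then $X$ is dihedral of order $2n$ and the claim follows. Otherwise $X$ acts arc-transitively on the graph of a thick $(n/2)$-gon $\Gamma_0$ of order $(m,m)$. Let $N$ be a minimal normal $p$-subgroup of $X$.

If $N$ does not preserve the two types of vertices of $\Gamma_0$, it is generated by a central polarity. A polarity reverses some edge. For planes this is Baer's theorem. For quadrangles, take the middle edge of the geodesic from a point to its image. A central polarity would therefore reverse every edge, which is absurd. So $N$ preserves types.

If $\Gamma_0$ is a plane, Kantor's theorem quoted in §1 gives the second conclusion.

Let $\Gamma_0$ be a quadrangle. The stabilizers in $N$ of two adjacent vertices have equal orders. They must coincide, since otherwise commutativity produces a 4-cycle. So $N$ is semiregular and $|N|$ divides $(m+1)(m^2+1)$. Our hypothesis then makes $p$ odd. If $p\mid m+1$, Lemma 2(a) gives $m^2+1<|N|\le m+1$. If $p\mid m^2+1$, Lemma 2(c) gives $(m+1)^2<|N|\le m^2+1$. Both are impossible. ∎

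**Proposition 6.** *$G$ is almost simple.*

*Proof.* By Proposition 4, the socle is a product $T_1\times\dots\times T_k$ of nonabelian simple groups, with trivial centralizer. For adjacent vertices $a,c$ put
$$I(a,c)=\{i: T_i\cap G_a\not\le G_c\}.$$
By Lemma 3 and connectedness, every $i$ lies in some $I(a,c)$. By duality, assume $I(L,x)\neq\emptyset$; this then holds for all flags. By (G5), $I(L,x)=\{i(x)\}$ for a label $i(x)$ that depends only on $x$. By (G4), $I(x,L)\subseteq\{i(x)\}$.

Suppose $k>1$. Then every line carries at least two labels, so (G5) gives $I(x,L)=\emptyset$. The labels divide the points of $L$ into blocks of equal size, and this size is at least 2.

Let $z\in T_1$ be an involution. Its fixed graph is ideal. On each fixed line, it fixes all points whose label is not 1. So $\operatorname{Fix}(z)$ is a proper ideal weak subpolygon of order $(s',t)$ with $3\le s\le2s'+1$. By (G3) and the parameter restrictions, $n=6$ and $s=t=3$.

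By (G6), $|G|=2^a3^c\cdot7\cdot13$. The $T_i$ are conjugate, since all occur as labels. By Burnside's theorem, their common order is divisible by 7 or 13. This contradicts $k>1$. ∎

From now on, $T$ denotes the socle of $G$.

## 5. Sporadic and alternating groups

Buekenhout and Van Maldeghem [BV1] proved that no almost simple group with sporadic socle is point-transitive on a finite thick hexagon or octagon.

If $T={}^2F_4(2)'$, then $\Phi$ divides $3^35^2\cdot13$. This forces $n=8$ and $\{s,t\}=\{2,4\}$. Then $H$ is a Sylow 2-subgroup, and $G_x,G_L$ are its maximal overgroups of indices 1755 and 2925 [A]. So $\Gamma$ is the Ree–Tits octagon or its dual.

**Proposition 7.** *$T$ is not an alternating group $A_k$.*

*Proof.* **Small degrees.** Let $n=6$ and $k\le30$. The numbers $\Phi_{\pm u}$ are consecutive values of $j^2+j+1$. One of them is prime to 7, and so divides $3\cdot13^2\cdot19$. It is therefore $3$, $13$, $57$ or $507$. The neighbours of $57$ are $43$ and $73$, and those of $507$ are $463$ and $7\cdot79$. Hence $u\le4$.

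Let $n=8$ and $k\le28$. The numbers $\Phi_{\pm u}$ are consecutive values of $2j^2+2j+1$. One of them is prime to 5, divides $13^2\cdot17$, and so is $13$ or $221$. The neighbours of $221$ are $181$ and $5\cdot53$. Hence $w\le18$.

In all these cases (G6) gives $11\nmid|G|$. So $k\le10$ and $13\nmid f$. This leaves only hexagons of order $(2,2)$, for which $5\nmid|G|$.

We may now assume $k\ge29$. Let $g$ be a 3-cycle.

**Suppose $g$ fixes a flag.** Two 3-cycles $y,z$ commute, or satisfy $(yz^{\pm1})^2=1$, or satisfy $(y^{-1}zyz^{\pm1})^2=1$. By (G4), the sets $G_x\setminus H$ and $G_L\setminus H$ cannot both contain 3-cycles. So, up to duality, $\operatorname{Fix}(g)$ is ideal. Let it have $v'$ points.

We claim that $v'^2\le4v$. If $\operatorname{Fix}(g)$ is a tree, its points lie within distance $n/2-1$ of one vertex. So $v'\le1+s(t+1)$ for $n=6$, and $v'\le(s+1)(w+1)$ for $n=8$. If it has order $(1,t)$, then $v'=2(1+t+\dots+t^{n/2-1})$ and $t\le s$. If it is a thick subhexagon, then $v'<2s'^3t^2$ and $s'^2t\le s$. The claim follows in each case.

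Put $\rho=v/v'=|g^G|/|g^G\cap G_x|$. Then
$$v\le4\rho^2\le4\binom k3^2<\binom{k'}{(k'-1)/2},$$
where $k'$ is the largest odd integer not exceeding $k$. By [DM, Theorem 5.2A], a subgroup of $A_k$ of such small index contains the alternating group on at least $k/2+1$ letters. Applied to $T_x$, this gives $\rho<8$ and $v<256$. So $\Gamma$ is a hexagon of order $(2,2)$, which was excluded above.

**Suppose $g$ fixes no flag.** Then $G_x$ or $G_L$ contains no 3-cycle. By Bochert's argument [DM, proof of Theorem 3.3B], a subgroup of $S_k$ without 3-cycles has index at least $\lceil k/2\rceil!$. Hence
$$\max(v,b)\ge\tfrac12\lceil k/2\rceil!>|g^G|^3.$$
In particular, $u>100$ if $n=6$.

If $g$ fixes a vertex, say a point, then its fixed points are pairwise opposite. Balls of radius $n/2-1$ about them are disjoint. So $|g^G|\ge1+s(t+1)$ for $n=6$, and $|g^G|\ge(s+1)(w+1)$ for $n=8$. If $g$ fixes no vertex, then $3\nmid st$, and Lemma 2 gives $|g^G|\ge\Psi_\lambda/2$ for some $\lambda$. Each of these bounds implies $|g^G|^3\ge\max(v,b)$, a contradiction. ∎

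## 6. Groups of Lie type

By the classification, we may now assume that $T$ is of Lie type over $\mathbb F_q$, where $q=p^e$, and is neither alternating nor the Tits group. We regard $G_2(2)'$ as $\mathrm{PSU}_3(3)$ and ${}^2G_2(3)'$ as $\mathrm{PSL}_2(8)$. Thick hexagons with $s=2$ or $t=2$ are classical [CT], so **we assume $s,t\ge3$ when $n=6$**.

Call $p$ *exceptional* if $n=6$, $p\ge7$, and $p$ divides both $\Phi$ and $\Delta$.

Choose $P\in\operatorname{Syl}_p(T\cap H)$ and $U\in\operatorname{Syl}_p(T)$ with $P\le U$. Put $B=N_T(U)$ and $\Sigma=\operatorname{Fix}(P)$. By Sylow's theorem, $N_G(P)$ is flag-transitive on $\Sigma$. So $\Sigma$ is a star, possibly a single edge, or a weak subpolygon whose order is congruent to $(s,t)$ modulo $p$.

We use the following standard facts [GLS, Chapters 2 and 3]. For a parabolic subgroup $R$, write $U_R=O_p(R)$.

**(L1)** (Borel–Tits) If $1\neq X=O_p(N_T(X))$, then $X=U_R$ for a proper parabolic $R$. A subgroup $Y\le T$ with $O_p(Y)\ne1$ lies in a proper parabolic normalized by $N_G(Y)$. If $U_R\le U$, no other $T$-conjugate of $U_R$ lies in $U$.

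**(L2)** A proper parabolic $R$ has at most $2|U_R|^{8/5}$ conjugates under $\operatorname{Aut}T$. Indeed, counting subwords in the Bruhat decomposition gives $|T:R|\le\prod(q_i+1)$ with $\prod q_i=|U_R|$, and $q_i+1\le q_i^{8/5}$. In type $D_4$, where three classes can fuse, the bound follows directly from the indices.

**(L3)** Let $Z\le Z(U)$ be a long root subgroup of order $q$; for Suzuki and Ree groups take $Z=Z(U)$. Two $\operatorname{Aut}T$-conjugates of $Z$ either generate a $p$-group of class at most 2, or generate $\mathrm{SL}_2(q)$, $\mathrm{PSL}_2(q)$ or $\mathrm{Sz}(q)$, in which they are centres of Sylow $p$-subgroups. The exceptions are ${}^2G_2(q)$, and a long and a short root subgroup of $G_2(3^e)$.

**(L4)** Let $p$ be odd, and let $\kappa$ be the number of nontrivial elements in $T$-conjugates of $Z$. For $T\ne{}^2G_2(q)$, the number $\kappa$ is even and $\kappa<2q^{2h-2}$, where $h$ is the dual Coxeter number of the untwisted type. If $p\ge7$ and $T\neq\mathrm{PSL}_2(q)$, then $h\ge3$ and $Q=O_p(N_T(Z))$ has order $q^{2h-3}$. In that case commutation induces a nondegenerate alternating $\mathbb F_q$-form on $Q/Z$.

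### 6.1. The star case

**Proposition 8.** *If $\Sigma$ is a star, then $T$ is $G_2(q)$, ${}^3D_4(q)$ or ${}^2F_4(q)$, and $\Gamma$ is its building.*

*Proof.* By duality, let $x$ be the only point of $\Sigma$. Then $p\mid s$, so $p\nmid v$. Hence $U$ fixes a point, which must be $x$, and $N_G(U)\le G_x$. Since $G=TN_G(U)$, the group $T$ is point-transitive. Moreover $T_x$ is a standard parabolic $R_J$.

Write a point collinear with $x$ as a coset $gR_J$ with $g\in B\omega B$, where $\omega\ne1$ is a minimal coset representative in the Weyl group. A reduced word for $\omega$ ends in a reflection $r_i$ with $i\notin J$. The $i$-panel of $gB$ contains at least two chambers in the cell $B\omega B$. These give two distinct points collinear with $x$.

After translating, we find two points at distance at most 4 in the orbit $O$ of $x$ under the minimal parabolic $R_i$. By (L1), $O$ is the set of all points fixed by $O_p(R_i)$. So $\operatorname{Fix}(O_p(R_i))$ contains a flag.

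The group $R_i$ is 2-transitive on $O$. Therefore this fixed graph is not a weak subpolygon, and must be a tree. Its centre is fixed by $R_i$, and so is a line. This line belongs to $\Sigma$, and we may take it to be $L$. Thus $P=U$ and $T_L=R_K$ with $i\in K\setminus J$.

Suppose $J\subseteq K$. Then $T_x$ fixes $L$, and hence fixes all lines through $x$. The corresponding $t+1\ge3$ sets $K\setminus J$ are nonempty and pairwise disjoint, and $N_G(U)$ permutes them transitively. So they are the three end nodes of a $D_4$ diagram. The negative root subgroups of two end nodes commute, contrary to (G5).

So there is $j\in J\setminus K$. By (G4), $r_ir_j$ has order at least $n\ge6$. Hence $T$ is one of the three listed groups, $J=\{j\}$ and $K=\{i\}$. Every line of $\Sigma$ has stabilizer $R_i$, because $N_G(U)$ permutes these lines transitively and normalizes $R_j$. Since $R_i$ does not fix $x$, there is only one such line. So $N_G(U)\le H$, the group $T$ is flag-transitive, and $\Gamma$ is its building. ∎

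### 6.2. The subpolygon case

In this subsection, $P\ne1$ and $\Sigma$ is a weak subpolygon. Call $\Sigma$ *special* if $n=6$ and $\Sigma$ has order $(1,m)$ or $(m,1)$, with $m>1$ and $p=m^2+m+1$. In that case $\{s,t\}\equiv\{1,m\}\pmod p$, so $p$ is exceptional.

**Lemma 9.** *Let $W\neq1$ be generated by those members of a $G$-invariant family of subgroups of $T$ that lie in $P$. Then one of the following holds:*

(i) *$W\le U_R\le P$ and $\operatorname{Fix}(W)=\operatorname{Fix}(U_R)$ for a proper parabolic $R$;*

(ii) *$n=6$, $p\le3$, and $\operatorname{Fix}(W)$ is an apartment;*

(iii) *$\operatorname{Fix}(W)=\Sigma$ is special.*

*Proof.* No other $G$-conjugate of $W$ lies in $P$. By Sylow's theorem, $N_G(W)$ is therefore flag-transitive on $\operatorname{Fix}(W)$. Let $P_1$ be the kernel of $P$ on this graph. It is a Sylow $p$-subgroup of the pointwise stabilizer of the graph in $T$. By the Frattini argument, $N_G(P_1)$ is flag-transitive on $\operatorname{Fix}(P_1)=\operatorname{Fix}(W)$.

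If $O_p(N_T(P_1))$ acts trivially on this graph, it equals $P_1$, and (L1) gives (i). Otherwise Lemma 5 gives (ii) or (iii). ∎

**Lemma 10.** *Let $X\ne1$ be a $p$-group whose fixed graph is an ideal weak subpolygon of order $(s',t)$. Then either $|X|$ divides $s-s'$, or $n=6$, $s'=1$, $s=t^3$ and $|X|$ divides $(t^3-1)(t^3-t)$. In both cases $|X|\le s-s'$.*

*Proof.* Consider the $s-s'$ non-fixed points on a fixed line. If $X$ is semiregular on them, we are done. Otherwise a nontrivial point stabilizer fixes a strictly intermediate ideal subpolygon, by (G2). By (G3) and $s\le t^3$, this forces $n=6$, $s'=1$ and $s=t^3$, and the intermediate subpolygon has order $(t,t)$.

Each nontrivial point stabilizer is then semiregular on the remaining $s-t$ points. Some orbit of $X$ has length dividing $s-1$. This gives the divisibility. Finally, $p\mid t^3-1$, so the $p$-part of $(t-1)^2t(t+1)(t^2+t+1)$ is less than $t^3$. ∎

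**Lemma 11.** *If $1\ne V\le P$ and $\operatorname{Fix}(V)$ is ideal, then $\Sigma$ is special and ideal. The dual statement also holds.*

*Proof.* Let $W$ be generated by the $G$-conjugates of $V$ in $P$. Then $\operatorname{Fix}(W)$ is ideal, say of order $(s',t)$ and with $v'$ points. It suffices to exclude Lemma 9(i). In that case the conjugates of $\operatorname{Fix}(U_R)$ cover all points. So (L2) and Lemma 10 give
$$v/v'\le2(s-s')^{8/5}.$$

If $s'=1$, then $v/v'>\frac27s^2(s+1)$, which contradicts this bound.

If $s'\ge2$, then $n=6$. Put $\rho=s/s'$. From $s'^2t\le s\le t^3$ and $t\ge3$ we get $\rho\ge6$ and $s'\le\rho^{1/2}$. Hence
$$v/v'>\tfrac23\cdot\tfrac{36}{43}\,\rho^3>2\bigl(\rho^{1/2}(\rho-1)\bigr)^{8/5}\ge2(s-s')^{8/5},$$
again a contradiction. ∎

**Lemma 12.** *Assume that $T\ne{}^2G_2(q)$, and that $G$ preserves root lengths if $T=G_2(3^e)$. Let $V\le Z$ fix a flag, where $|V|>\sqrt q$, or $q=4$ and $|V|=2$. Then $\operatorname{Fix}(V)$ is ideal or full.*

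*Proof.* Suppose not. Then there are conjugates $V_1\le G_x$ and $V_2\le G_L$ of $V$, neither contained in $H$. Consider any such pair, and let $Z_i\ge V_i$ be the corresponding conjugates of $Z$. Choose $y\in V_1\setminus H$ and $z\in V_2\setminus H$.

The relation $[[y,z],y]=1$ would contradict (G4) with $k=4$. So $K=\langle Z_1,Z_2\rangle$ is one of the rank one groups in (L3). If $q\in\{2,4\}$, then $yz$ has order at most 5, again contrary to (G4).

Otherwise, the subgroup lists of Dickson and Suzuki show that $V_i$, together with any nontrivial element of $V_{3-i}$, generates $K$. Since $K$ fixes neither $x$ nor $L$, we get $V_1\cap H=V_2\cap H=1$.

This holds for every such pair. By connectedness, all nontrivial elements of $V$ therefore have fixed graph $\operatorname{Fix}(V)$. The $N_T(Z)$-conjugates of $V$ generate $Z$, and each meets $V$ nontrivially because $|V|^2>q$. So $\operatorname{Fix}(Z)=\operatorname{Fix}(V)$, and we may take $V=Z$.

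Now choose nontrivial $y\in Z_1$ and $z\in Z_2$ with $yzy=zyz$, or with $(yz)^5=1$ if $K=\mathrm{Sz}(q)$. This contradicts (G4). ∎

**Proposition 13.** *$\Sigma$ is special. In particular, $p$ is exceptional.*

*Proof.* Suppose not. By Lemma 9 with $W=P$, either $P=U_R$, or $n=6$, $p\le3$ and $\Sigma$ is an apartment. In the apartment case with $p=3$, we have $s\equiv t\equiv1\pmod3$. Thus $f_3=3$ and $|U:P|\le3$.

By Lemma 11, it suffices to find $1\neq V\le P$ whose fixed graph is ideal or full.

*The groups $\mathrm{PSL}_2(3^e)$ and ${}^2G_2(3^e)$.* Here $e\ge3$ and $|U:P|\le3$. By the subgroup lists of Dickson and Kleidman [Kl], $T_x$ and $T_L$ lie in $B$. Since $P=U$ or $3\nmid\theta$, we get $P=O_3(T_x)=O_3(T_L)$. Then $P$ is normal in $\langle G_x,G_L\rangle=G$, a contradiction.

*The group $G_2(3^e)$, when $G$ interchanges root lengths.* By duality, assume that point stabilizers interchange root lengths. Let $y$ be a point of $\Sigma$. Since $|P|\ge q^5$, the group $T_y$ lies in a parabolic [Kl], and $O_3(T_y)\ne1$. By (L1), $T_y$ lies in a Borel subgroup $B_y$ normalized by $G_y$.

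The centre of $O_3(B_y)$ lies in $P$ and is normal in $G_y$. So it fixes all lines through $y$. Either $U$ is the only Sylow subgroup containing $P$, or $P$ is the radical of a maximal parabolic. In both cases these centres contain a common root subgroup $V$. By (G2), $\operatorname{Fix}(V)$ is ideal.

*All other groups.* If $P=U_R$, then $Z\le P$. In the apartment case with $p=3$, we have $Z\le[U,U]\le P$. In both cases Lemma 12 applies to $Z$.

It remains to treat an apartment with $p=2$. If $q\le4$, Lemma 3 puts a conjugate of an involution of $Z$ in $P$, and Lemma 12 applies.

Let $q\ge8$. The group $N_G(P)$ induces the dihedral group of order 12 on $\Sigma$, and $Z\le N_G(P)$ acts with kernel $Z\cap P$. If the image of $Z$ had order 4, it would contain reflections of both classes. Two conjugates of elements of $Z$ would then have a product of order divisible by 6. But by (L3), such a product has odd order or order dividing 4. Hence $|Z\cap P|\ge q/2>\sqrt q$, and Lemma 12 applies to $Z\cap P$. ∎

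### 6.3. The case $P=1$

For $p$ odd and $T\ne\mathrm{PSL}_2(q)$, the order formulas give $|\operatorname{Aut}T|_{p'}\le2e|U|^2/q$. By Lemma 3, $|H|$ is even. So, whatever $P$ is,
$$f_{p'}\le|U|^2/3.\tag{1}$$

For $T=\mathrm{PSL}_2(q)$ the group $G/T$ is abelian, so $G=TG_xG_L$. The number of $T$-orbits on points therefore divides $s+1$. For $q$ odd this gives
$$\Phi\mid|T:T_x|,\qquad \Phi_{p'}\mid(q^2-1)/8.\tag{2}$$

**Proposition 14.** *If $P=1$, then $p$ is exceptional.*

*Proof.* Suppose that $P=1$ and $p$ is not exceptional. Then $|U|$ divides $f$, and $p$ is odd by Lemma 3. There are four cases.

**Case 1: $p\nmid\Phi$.** Here $|U|\le\theta$, while $\Phi>\theta^2/3$. This contradicts (1) or (2).

**Case 2: $p\nmid\theta$.** Here $|U|$ divides some $\Phi_\lambda$, and $f_{p'}\ge\theta\Psi_\lambda>\Phi_\lambda^2/3$. By (1), $T=\mathrm{PSL}_2(q)$. By (2) and (P2), $n=6$. Also $p\neq3$, since $9\nmid\Phi$.

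Lemma 2(c) gives $\theta\Psi_\lambda\mid q^2-1$. As $u\ge3$, we have $\theta\Psi_\lambda>\Phi_\lambda^2/2$. So $q=\Phi_\lambda$ and $\theta\Psi_\lambda=\Phi_\lambda^2-1$. This forces $\lambda=-u$ and $u^2-u+1\mid4u-5$, so $u=3$. But $16\cdot7\neq13^2-1$.

**Case 3: $n=6$, and $p$ divides $\theta$ and $\Phi$.** Then $p\mid\Delta$, so $p=3$. It follows that $s\equiv t\equiv-1\pmod3$, so $s,t\ge5$. Thus $|U|\le3\theta$ and $\Phi/3>\theta^2/6\ge|U|^2/54$.

For $T\ne\mathrm{PSL}_2(q)$, the part of $|\operatorname{Aut}T|$ prime to 6 is less than $|U|^2/54$. The closest case is $\mathrm{PSL}_3(3)$, where it is 13. This is a contradiction, so $T=\mathrm{PSL}_2(3^e)$.

If $e$ is even, then $80\mid q^2-1$ and $5\nmid\Phi$, so $\Phi/3<q^2/80$. This is again a contradiction.

If $e$ is odd, all subgroups of order 3 in $T$ are conjugate. They fix no flag, so by duality we may assume $3\nmid|T_L|$. Then $q\le3(t+1)$. Now (2) gives $\Phi<27(t+1)^2/8$, which is impossible for $s\ge5$.

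**Case 4: $n=8$, and $p$ divides $\theta$ and $\Phi_\lambda$.** By duality, $p\mid t+1$. Then $p\nmid s+1$, and
$$|U|\le f_p\le(t+1)\Phi_\lambda<\Psi_\lambda .$$
For $w\ge18$, the last inequality follows from $t\le w^{2/3}$. For $w=8$, the pair $(t+1,\Phi_\lambda)$ is $(5,5)$ or $(3,9)$, and it is immediate.

By Lemma 2(b), the odd number $\Psi_\lambda$ divides $\kappa$. Except for $\mathrm{PSL}_2$, $\mathrm{PSL}_3$, $\mathrm{PSU}_3$ and ${}^2G_2$, we have $|U|\ge q^{2h-2}>\kappa/2$, which is a contradiction. We treat these four families separately.

**Case 4a: $T=\mathrm{PSL}_3(q)$, $\mathrm{PSU}_3(q)$ or ${}^2G_2(q)$.** Here $|U|=q^3$ and $\kappa=(q^3-\varepsilon)(q+\varepsilon)$ with $\varepsilon=\pm1$. Since $8\mid\kappa$, the integer $d=\kappa/\Psi_\lambda$ is at least 8.

Suppose $\lambda=0$. The smaller of $(t+1)_p$ and $(w+1)_p$ divides $s-1$. So $q^3\le f_p\le(w+1)\sqrt{3w/2}$. Then $\kappa\le\frac43q^4<3w^2<8\Psi_0$, a contradiction.

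So $\lambda=\pm u$ and $p\equiv1\pmod4$. If $w\le72$, then $t\le17$ and $\Phi_\lambda\in\{5,13,25,41,61,85\}$. This forces $q=5$ and $\Phi_\lambda=25$, and then $\Psi_\lambda\ge247>\kappa/8$.

Hence $w\ge98$, so that
$$t+1<1.05\,w^{2/3},\qquad\Phi_\lambda<1.16\,w,\qquad\Psi_\lambda>0.87\,w^2 .$$
From $\kappa\ge8\Psi_\lambda$ we get $q\ge17$. Thus $\kappa<1.06\,q^4$ and $w<1.11\,q^2d^{-1/2}$. Put $\pi=(\Phi_\lambda)_p$. Since $q^3\le(t+1)\pi$,
$$q^{5/3}d^{1/3}/1.13<\pi<1.29\,q^2d^{-1/2}.$$
It follows that $\pi\mid q^2$ and $d^{5/6}<1.46\,q^{1/3}$. As $d\ge8$, we get $q>58$.

By (P2), $\pi$ divides $\kappa^2+16d^2$. So it divides $16d^2+1+2\varepsilon q$, which is odd and hence nonzero. Thus $\pi\le16d^2+2q+1$. Dividing by $q^{2/3}d^{1/3}$ gives $q/1.13<35+q^{1/3}$. This is false for $q>58$.

**Case 4b: $T=\mathrm{PSL}_2(q)$.** If $p\nmid|T_x|$, then $q\mid\Phi_\lambda$, contrary to (2) and (P2). So $p$ divides $|T_x|$. By Dickson's list, either $T_x$ lies in a Borel subgroup, or $T_x\ge\mathrm{PSL}_2(q_0)$ with $|T_x|_p=q_0$, $q=q_0^j$ and $j\ge2$.

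In the Borel case, $T\cap H$ is cyclic. By Lemma 3 it contains an involution $z$, which is unique. So the solvable group $C_G(z)$ is flag-transitive on $\operatorname{Fix}(z)$. Since $st$ is even, Lemma 5 shows that $\operatorname{Fix}(z)$ is a star. But all vertices of one type have odd degree. As in Lemma 3, each of them is within distance 4 of $\operatorname{Fix}(z)$. This is impossible for a star.

In the subfield case, put $E=(q^2-1)/(q_0^2-1)$. Since $|T:T_x|$ divides $v$, (2) gives $\Phi_\lambda=cq_0^{j-1}$ and $E=cd\Psi_\lambda$ for positive integers $c,d$. Now $E<\frac98q_0^{2j-2}$ and $\Psi_\lambda>\Phi_\lambda^2/4$. So $c=1$ and $d\le4$.

If $j\ge3$, then $q_0^2\mid\Phi_\lambda$ and $E\equiv1\pmod{q_0^2}$. By (P2), $q_0^2$ divides $2d-1$ or $16d^2+1$. These numbers are squarefree for $d\le4$, a contradiction.

If $j=2$, then $\Phi_\lambda=q_0$ divides $t+1$. This forces $(s,t)=(2,4)$ and $q_0=5$. Then $E=26<117=\Psi_\lambda$, a contradiction. ∎

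### 6.4. Hexagons of order $(s,s^3)$

**Proposition 15.** *If $n=6$ and $t=s^3$, then $p$ is not exceptional.*

*Proof.* Put $\sigma=s^2+s+1$. Then
$$\theta\Phi_{-u}=(s+1)^2(s^2-s+1)^2\sigma,\qquad \Phi_u=s^4-s^2+1>\sigma^2/3,\qquad\Delta=s^2\Phi_{-u}.$$
Suppose $p$ is exceptional. Then it divides $s^2-s+1$ or $\sigma$. In both cases $f_p\le\sigma^2$, and $D=(\theta\Phi_{-u})_{p'}$ exceeds $\sigma^2$.

*We first show that $|U|>\sigma^2$.* For $T\ne\mathrm{PSL}_2(q)$ this follows from (1). So suppose $T=\mathrm{PSL}_2(q)$ and $q\le\sigma^2$.

Let $r$ be a prime dividing $\Phi_u$. By (2), $r\mid q-\varepsilon$ for some $\varepsilon=\pm1$. Also $s,t\not\equiv0,1\pmod r$. A nontrivial Sylow $r$-subgroup of $T\cap H$ would fix a thick subhexagon, on which its solvable normalizer would be flag-transitive. This contradicts Proposition 4.

So elements of order $r$ in $T$ fix no flag. Their $G$-classes have size dividing $eq(q+\varepsilon)$, and Lemma 2(c) gives $D\mid e(q+\varepsilon)$. Since $D>2e$, the sign $\varepsilon$ is the same for all $r$. Hence $2\Phi_u\mid q-\varepsilon$.

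For $s\ge4$ this contradicts $q\le\sigma^2$. For $s=3$ we have $q\in\{7,13,49,169\}$, and none of these is $\pm1$ modulo 73. This proves $|U|>\sigma^2$.

*Next we bound $Z\cap P$.* Since $|U|>f_p$, we have $P\ne1$. Since $p\nmid st$, the graph $\Sigma$ is not a star, so it is special by Proposition 13. Thus $p\mid\sigma$ and $f_p\le\sigma$, which gives $|P|>\sigma$.

By the dual of Lemma 10, $\Sigma$ is not full. By (G3), it is not ideal. Lemmas 11 and 12 now give $|Z\cap P|\le\sqrt q$. If $T=\mathrm{PSL}_2(q)$, this yields $q\le f_p^2\le\sigma^2$, a contradiction.

Otherwise, compose the form in (L4) with a nonzero $\mathbb F_p$-linear functional that vanishes on $Z\cap P$. The image of $Q\cap P$ in $Q/Z$ is totally isotropic for the resulting nondegenerate form. So $\sigma\ge|Q:Q\cap P|\ge q^{h-3/2}$, and
$$\kappa<2q^{2h-2}\le2\sigma^{8/3}<3s^6 .\tag{3}$$

*Finally we contradict (3).* Let $1\ne g\in Z$. Suppose first that $g$ fixes no flag. We have $\gcd(\theta\Phi_u,\theta-2s^2)\le2$, so Lemma 2(d) gives $\kappa\ge\theta\Phi_u/2>3s^6$.

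Suppose instead that $g$ fixes $f'>0$ flags. Its fixed graph is a weak subhexagon whose lines all have degree at least 3. By (G2) and (G3), $f'\le2(s^2+1)\Phi_{-u}$. Each flag is fixed by at least $p-1\ge6$ generators of conjugates of $\langle g\rangle$. Therefore
$$\kappa\ge\frac{6f}{f'}\ge\frac{3\theta\Phi_u}{s^2+1}>3s^6 .$$
Both cases contradict (3). ∎

## 7. Proof of the theorems

By Proposition 6 and §5, $G$ is almost simple of Lie type. The Tits group, and hexagons with $\min(s,t)=2$, have already been dealt with.

If $p$ is not exceptional, Propositions 13 and 14 show that $\Sigma$ is a star. Proposition 8 then identifies $\Gamma$.

For $n=8$ no prime is exceptional. This proves Theorem A.

For $n=6$ we have $\Phi=s^2t^2+st+1$ and $\Delta=s^2+st+t^2$. An exceptional prime divides both, and is $1$ modulo $3$ by (P1). This gives cases 2 and 3 of Theorem B. If $s=t$, then $\Delta=3s^2$, so no prime is exceptional. Proposition 15 and its dual give the rest of case 1. ∎
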